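\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\def\R{\mathbb R}
\def\H{\mathbb H}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Closed surfaces and conformal currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every laminar measure on a closed hyperbolic $3$-manifold is a limit of measures carried by connected closed quasi-Fuchsian surfaces. Hence closed surfaces are dense among Labourie's conformal currents, as closed geodesics are among geodesic currents. One application is that the entropy of all essential surfaces, counted by area, takes the same value on every closed hyperbolic $3$-manifold.

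The proof restricts the $\PSL(2,\R)$-action to a free subgroup and closes up the resulting surfaces with Kahn--Markovic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

On a closed negatively curved manifold, every invariant probability measure of the geodesic flow is a limit of measures on closed orbits (Sigmund \cite{sigmund}). Equivalently, weighted closed geodesics are dense among geodesic currents (Bonahon \cite{bonahon}). This fact lets one pass freely between lengths of closed curves and ergodic theory.

For surfaces in a hyperbolic $3$-manifold the flow is replaced by an action of $\PSL(2,\R)$, a point of view that goes back to Gromov \cite{gromov} and Labourie \cite{random,labourie}. Lowe and Neves \cite{lowe-neves}, following Calegari--Marques--Neves \cite{cmn}, used this action as follows. They realized the Liouville measure as a limit of connected closed surfaces, computed areas on the limit, where homogeneity turns them into explicit averages, and deduced sharp counting results.

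Their surfaces become totally geodesic, so Ratner's theorem identifies the possible limits. No such classification exists for the other invariant measures and, to our knowledge, it has been open whether the theorem of Sigmund and Bonahon holds for surfaces. We prove that it does. This makes the method of Lowe and Neves available for surfaces that are far from totally geodesic.

Throughout, $(M,g_0)=\Gamma\backslash\H^3$ is a closed oriented hyperbolic $3$-manifold, $G=\PSL(2,\C)$, and $H=\PSL(2,\R)$. Essential surfaces are closed, connected, and orientable.

\subsection{Laminar Measures}
Let $Y_K$ be the space of maps $\phi:\hat\R\to\hat\C$ that extend to $K$-quasiconformal homeomorphisms of the sphere, with the uniform topology. The group $G$ acts on the left, $H$ acts on the right, and
$$X_K:=\Gamma\backslash Y_K$$
is compact. Note that $X_1$ is the frame bundle $F(M)=\Gamma\backslash G$. A {\em laminar measure} is an $H$-invariant probability measure on some $X_K$. The laminar measures of \cite{labourie,lowe-neves} live on conformal minimal immersions $\H^2\to\H^3$, and give laminar measures in our sense by taking boundary values.

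We call $\phi\in Y_K$ {\em closed} if there are a torsion-free cocompact lattice $\Lambda<H$ and a homomorphism $\rho:\Lambda\to\Gamma$ with $\phi\lambda=\rho(\lambda)\phi$ for all $\lambda\in\Lambda$. Then $\rho(\Lambda)$ is a quasi-Fuchsian surface group with limit set $\phi(\hat\R)$. The Haar probability measure of $\Lambda\backslash H$ is mapped by $h\mapsto\Gamma\phi h$ to a laminar measure $\delta_\phi$.

\subsection{Conformal Currents}
Let $QC_K=\{\phi(\hat\R):\phi\in Y_K\}$ be the space of $K$-quasicircles, with the Hausdorff topology. A {\em conformal current} \cite{labourie,marques-neves} is a $\Gamma$-invariant Radon measure on some $QC_K$. A quasi-Fuchsian surface group $\Pi<\Gamma$ with limit set $\sigma$ defines the current
$$c_\Pi:=\sum_{\gamma\in\Gamma/\Pi}\delta_{\gamma\sigma}.$$
Marques and Neves \cite{marques-neves} used the intersection of conformal currents with geodesic currents to obtain entropy inequalities and a proof of Mostow rigidity.

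\subsection{Motivation}
Labourie \cite{random} asked how the closed leaves of such phase spaces are distributed. Kapovich and Nagnibeda \cite{kn} raised the density problem for currents on closed subsets of the boundary of a hyperbolic group. They solved it for free groups, and Sasaki \cite{sasaki} solved it for surface groups.

For $3$-manifolds, the approximation theorems we know of concern the case $K=1$, and all rely on Kahn--Markovic \cite{km}. Labourie \cite{labourie} approximated the Liouville measure by weighted unions of surfaces, and Lowe--Neves \cite[Proposition 6.1]{lowe-neves} by connected ones. Al Assal \cite{al-assal} obtained all convex combinations of the volume measure of the Grassmann bundle with closed totally geodesic surfaces. Kahn--Markovi\'c--Smilga \cite{kms} studied the limits of random nearly Fuchsian surfaces.

The closest results for $K>1$ approximate groups rather than measures. Bowen \cite{bowen} showed that a finitely generated free subgroup of $G$ can be virtually perturbed into $\Gamma$. Rao \cite{rao} showed that a quasi-Fuchsian group of genus two has finite index subgroups that are conjugate into $\Gamma$ by almost conformal maps.

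\subsection{Main Theorems}

\begin{thm}\label{dense.thm}
For every $K>1$ there is $K'\geq K$, depending only on $K$, such that every laminar measure on $X_K$ is the weak limit of a sequence $\delta_{\phi_m}$ with $\phi_m\in Y_{K'}$ closed. Moreover $K'\to1$ as $K\to1$.
\end{thm}

The measure need not be ergodic, and each $\delta_{\phi_m}$ comes from one connected surface. For measures on $X_1$ a diagonal argument gives asymptotically Fuchsian surfaces, as in the results quoted above. We do not claim that one can take $K'=K$.

The minimal surface entropy of \cite{cmn} counts only nearly Fuchsian surfaces. Theorem \ref{dense.thm} allows us to count all of them. Given a metric $g$ on $M$ and a homotopy class $\Pi$ of essential surfaces, let $\area_g(\Pi)$ be the least area in the class, and set
$$E_{\rm all}(g):=\liminf_{L\to\infty}\frac{\ln\#\{\Pi:\area_g(\Pi)\leq4\pi(L-1)\}}{L\ln L}.$$
Let $\Area(g/g_0)$ be Gromov's average area ratio, that is, the mean value on the Grassmann bundle $Gr_2(M,g_0)$ of the ratio between the area elements of $g$ and $g_0$. For a quasi-Fuchsian manifold $Q$ of genus $l$, let $4\pi(l-1)a(Q)$ be the least area of a surface homotopy equivalent to $Q$, and set
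$$a_*:=\inf_Q a(Q).$$
The infimum runs over all quasi-Fuchsian manifolds of all genera, so it does not involve $M$.

\begin{thm}\label{entropy.thm}
Every metric $g$ on $M$ satisfies
$$\Area(g/g_0)\,E_{\rm all}(g)\geq 2/a_*,$$
with equality exactly when $g$ is a constant multiple of $g_0$. In particular $E_{\rm all}(g_0)=2/a_*$ is the same for all $M$.
\end{thm}

This is the counterpart, for all essential surfaces, of \cite[Theorem 1.2]{lowe-neves}. The Gauss equation and the stability inequality give $1/2\leq a_*<1$. We do not know the value of $a_*$.

The density of closed surfaces among currents follows from Theorem \ref{dense.thm}.

\begin{cor}\label{currents.cor}
For every $K$ there is $K''$ such that every conformal current on $QC_K$ is a weak limit of currents $t_mc_{\Pi_m}$, where $t_m>0$ and $\Pi_m<\Gamma$ are quasi-Fuchsian surface groups with limit sets in $QC_{K''}$.
\end{cor}

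\begin{proof}[Proof of Corollary \ref{currents.cor}]
By Lemma \ref{currents.lemm} the current is a multiple of $c_\mu$, for a laminar measure $\mu$ on $X_{K^2}$. Theorem \ref{dense.thm} gives $\delta_{\phi_m}\to\mu$. By the same lemma, the currents associated with $\delta_{\phi_m}$ have the stated form and converge to $c_\mu$.
\end{proof}

\subsection{Sketch of proofs}
A map from the frame bundle of a closed hyperbolic surface to $X_K$ that almost commutes with the action is shadowed by a closed orbit. So, given $\mu$, we need such a pseudo-orbit whose values are distributed almost like $\mu$.

Take a hyperbolic surface $S_0$ of very large area whose boundary is one geodesic of length $1$. Its fundamental group is a free subgroup of $H$ and preserves $\mu$. An argument of Bowen \cite{bowen} then produces a pseudo-orbit with the right distribution on a finite cover of $S_0$. It remains to close up this cover by adding area proportional to its boundary length, with a constant that does not depend on $S_0$.

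The difficulty is that the leaves can be rough at all scales, while the only closed surfaces at our disposal are nearly totally geodesic. We push the arcs of each quasicircle that lie beyond the funnels into a complementary domain, where they become smooth. This operation commutes exactly with the free group, and it makes the pseudo-orbit almost totally geodesic deep in the funnels. There we attach thin bridges, which break the boundary into curves of bounded length. These curves have finitely many types, so their possible sums generate a finitely generated abelian group. This gives the linear bound on the added area. Chains of Kahn--Markovic surfaces then join the boundary curves in pairs.

The bridges and the gradual rotation along the chains are modelled on the hamster wheels and umbrellas of Kahn--Wright \cite{kw}. Regluing nearly Fuchsian surfaces along common geodesics is also used in \cite{lm,al-assal}.

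For Theorem \ref{entropy.thm} we follow the scheme of \cite[Section 6]{lowe-neves}. The Liouville measure is replaced by the average of all $G$-translates of the least area surface of a quasi-Fuchsian manifold, and Theorem \ref{dense.thm} supplies the closed surfaces. The Ricci flow part of \cite{lowe-neves} is not needed.

\section{Preliminaries}\label{prelim}

Let $\H^2\subset\H^3$ be the plane bounded by $\hat\R$, and let $o\in\H^2$ be the point at height $1$ above $0$. The stabilizer $\hat H={\rm PGL}(2,\R)<G$ of $\hat\R$ is the full isometry group of $\H^2$. It acts on $X_K$ on the right. Set $|k|:={\rm dist}(o,ko)$ and
$$a_z(\zeta):=e^z\zeta\quad(z\in\C),\qquad\omega(\zeta):=-1/\zeta,$$
so that $\omega a_z=a_{-z}\omega$. We identify $\hat H$ with the orthonormal frames of $\H^2$, and $H$ with the positive ones. Acting on the right, $a_t$ ($t\in\R$) is the geodesic flow along the first vector, $a_{i\pi}$ reverses the second vector, and $\omega$ reverses both. On $F(M)$, $a_t$ is the frame flow and $a_{i\theta}$ is the rotation about the first vector.

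\subsection{Quasiconformal maps}
For $\phi\in Y_K$ let $\Omega(\phi)\in G$ be the M\"obius map that agrees with $\phi$ at $0,1,\infty$, and let $\phi^0:=\Omega(\phi)^{-1}\phi$. The normalized maps $\phi^0$ form a compact set. Fix a left-invariant Riemannian metric on $G$ and put
$$d(\phi,\psi):=d_G(\Omega(\phi),\Omega(\psi))+\sup_{\hat\R}d_{S^2}(\phi^0,\psi^0).$$
This metric is $G$-invariant and descends to $X_K$. Since $G\backslash Y_K$ is compact, compact subsets of $\hat H$ act uniformly equicontinuously on $Y_K$ and on $X_K$.

Give $H$ the pseudo-metric $|h^{-1}h'|$, so that it is coarsely identified with $\H^2$, and set $u_\phi(h):=\Omega(\phi h)o$. We use three standard facts.
\begin{itemize}
\item[(Q1)] For $\phi\in Y_K$, the map $u_\phi:H\to\H^3$ is a quasi-isometric embedding with boundary values $\phi$, and its constants depend only on $K$. Conversely, the boundary map of a quasi-isometric embedding $\H^2\to\H^3$ is quasi-M\"obius, and so lies in some $Y_K$ with $K$ depending only on the constants \cite{tukia}.
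\item[(Q2)] Given $\lambda,c$, there are $D,\lambda',c'$ such that a map $H\to\H^3$ that is a $(\lambda,c)$-quasi-isometric embedding on every ball of radius $D$ is a $(\lambda',c')$-quasi-isometric embedding \cite[Chapter 3]{cdp}.
\item[(Q3)] Given $K>1$, there is $s>0$ such that a quasi-M\"obius embedding $\phi$ lies in $Y_K$ whenever $(\phi h)^0$ is uniformly within $s$ of the inclusion for every $h\in H$. Indeed, affine $h$ show that $\phi^0$ is quasisymmetric with small distortion, and the extension theorem of Tukia--V\"ais\"al\"a \cite{tv} applies.
\end{itemize}

\subsection{The frame flow}
We say that $\xi\in F(M)$ is {\em $(\ell,\varepsilon)$-periodic} if $\xi a_\ell=\xi a_z$ for some $z\in\C$ with $|z|\leq\varepsilon$. Such a frame is tangent to an oriented closed geodesic of complex length $\ell-z$. Closed geodesics need not be primitive. Mixing and the Anosov closing lemma give the following.
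\begin{itemize}
\item[(F1)] Given $\varepsilon>0$, there is $T\geq6$ such that for all $\xi,\xi'\in F(M)$ some $\zeta\in F(M)$ has $d(\zeta,\xi)\leq\varepsilon$ and $d(\zeta a_T,\xi')\leq\varepsilon$.
\item[(F2)] Given $\varepsilon>0$, there is $\varepsilon'>0$ with the following property. Consider a cyclic sequence of at most eight orbit segments of the frame flow, each of length at least $1$, with total length $\ell$ and jumps at most $\varepsilon'$. Then there is an $(\ell,\varepsilon)$-periodic $\xi$ such that $\xi a_t$ is within $\varepsilon$ of the broken orbit at each time $t\in[0,\ell]$.
\end{itemize}

\subsection{Kahn--Markovic surfaces}
A closed geodesic is {\em $(R,\varepsilon)$-good} if its complex length is within $2\varepsilon$ of $2R$. A pair of pants in $M$ is {\em good} if its three complex half-lengths are within $\varepsilon$ of $R$. Its {\em feet} are the unit normal vectors to the cuffs that point along the three short orthogeodesics. A {\em good assembly} is a closed orientable surface glued from good pants so that the feet on the two sides of each cuff differ by a complex translation within $\varepsilon/R$ of $1+i\pi$.

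The {\em model} of an assembly is the hyperbolic surface with the same gluing pattern, cuffs of length $2R$, and shears equal to $1$. A {\em cuff frame} of the model has its first vector tangent to a cuff, so its second vector points into one of the adjacent pants. Let $e$ be the map from cuff frames to $F(M)$ that sends the frame $p$ at each foot to the frame at the corresponding foot in $M$, and satisfies
\begin{equation}\label{affine}
e(pa_t)=e(p)a_{tl/2R},
\end{equation}
where $l$ is the complex length of the cuff in $M$.

The next theorem summarizes the construction of Kahn--Markovic \cite{km}. For (a), which comes from the equidistribution of feet, see \cite[Section 2]{lm}, \cite[Sections 3 and 5]{kw}, and \cite{al-assal}. Part (b) is the bounded distortion estimate of \cite[Appendix A]{kw}.

\begin{thm}\label{km.thm}
Let $\delta,D>0$. For all sufficiently small $\varepsilon$, and all $R$ sufficiently large in terms of $\delta,D,\varepsilon$, and $M$, the following hold.
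\begin{itemize}
\item[(a)] The feet of good pants are $\varepsilon$-dense in the unit normal bundle of every good geodesic, and every good pair of pants occurs in a good assembly.
\item[(b)] In a good assembly, $d(e(pk),e(p)k)\leq\delta$ whenever $p$ and $pk$ are cuff frames, with $k\in\hat H$ and $|k|\leq D$.
\end{itemize}
\end{thm}

\section{Pseudo-orbits and currents}

\subsection{Pseudo-orbits}
Let $S$ be a hyperbolic surface, possibly disconnected and with convex boundary, and let $\Fr(S)$ be the bundle of all its orthonormal frames. For $p\in\Fr(S)$ and $k\in\hat H$, the frame $pk$ is defined when the geodesic segment that corresponds to $[o,ko]$ stays in $S$. A {\em $\delta$-pseudo-orbit} is a map $x:\Fr(S)\to X_K$, not necessarily continuous, such that
$$d(x(pk),x(p)k)\leq\delta\quad\mbox{whenever $|k|\leq1$ and $pk$ is defined.}$$
The following closing lemma is of a familiar kind. Compare \cite{bowen} and the Sullivan maps of \cite{klm}.

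\begin{lemm}\label{closing.lemm}
For $K>1$ there is $K^*=K^*(K)\geq K$, with $K^*\to1$ as $K\to1$, such that for every $\varepsilon>0$ there is $\delta>0$ with the following property. If $S=\Lambda\backslash\H^2$ is closed, connected, and oriented, and $x:\Fr(S)\to X_K$ is a $\delta$-pseudo-orbit, then there is $\phi\in Y_{K^*}$, closed with respect to $\Lambda$, such that
$$d(\Gamma\phi h,x(\Lambda h))\leq\varepsilon\quad\mbox{for all }h\in H.$$
\end{lemm}

\begin{proof}
We first lift $x$. For $h\in H$ let $O_h\subset Y_K$ be the $\Gamma$-orbit over $x(\Lambda h)$. Its points are uniformly separated. So if $\delta$ is small and $|h^{-1}h'|\leq1$, there is a $\Gamma$-equivariant bijection $O_h\to O_{h'}$ that sends $\psi$ to the unique point within $\delta$ of $\psi h^{-1}h'$. By equicontinuity these bijections are compatible on triples of diameter at most $1$. Every closed chain with steps at most $1$ can be contracted across such triples, because $\H^2$ is geodesic and simply connected. Hence there is a lift $\tilde x:H\to Y_K$ that is a $\delta$-pseudo-orbit, and it is unique up to $\Gamma$. Uniqueness gives a homomorphism $\rho:\Lambda\to\Gamma$ with $\tilde x(\lambda h)=\rho(\lambda)\tilde x(h)$.

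Set $u(h):=\Omega(\tilde x(h))o$. Given $D'$, equicontinuity shows that for $\delta$ small
\begin{equation}\label{local}
{\rm dist}(u(hk),u_{\tilde x(h)}(k))\leq1\quad\mbox{for all }h,k\in H\mbox{ with }|k|\leq D'.
\end{equation}
By (Q1) and (Q2), once $D'$ is large, $u$ is a quasi-isometric embedding whose constants depend only on $K$. Its boundary map $\phi$ is $\rho$-equivariant and lies in $Y_{K^*}$, for some $K^*$ depending only on $K$.

By \eqref{local} and the Morse lemma, the Gromov product of $\phi h(t)$ and $\tilde x(h)(t)$ based at $u(h)$ tends to infinity with $D'$, uniformly in $h\in H$ and $t\in\hat\R$. Therefore $\Omega(\tilde x(h))^{-1}\phi h$ is uniformly close to $\tilde x(h)^0$, and $d(\phi h,\tilde x(h))\leq\varepsilon$ when $D'$ is large.

Finally, we may assume that $\varepsilon\leq K-1$. As $K\to1$, all the maps $(\phi h)^0$ then tend uniformly to the inclusion. By (Q3) we can take $K^*\to1$.
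\end{proof}

\subsection{Currents}
The next lemma is a version of Labourie's correspondence between laminar measures and currents \cite{labourie}.

\begin{lemm}\label{currents.lemm}
There is a weakly continuous map $\mu\mapsto c_\mu$ from laminar measures on $X_K$ to currents on $QC_K$, compatible with increasing $K$. If $\phi$ is closed, then $c_{\delta_\phi}$ is a positive multiple of $c_{\rho(\Lambda)}$. Every current on $QC_K$ is a multiple of $c_\mu$ for some laminar measure $\mu$ on $X_{K^2}$.
\end{lemm}

\begin{proof}
The group $H$ acts freely and properly on $Y_K$. Let $f\in C_c(QC_K)$. Each curve in the support of $f$ contains three uniformly separated points. Hence the maps $\phi$ with $\phi(\hat\R)\in{\rm supp}\,f$ lie in the $H$-saturation of a compact set, and there is $0\leq b\in C_c(Y_K)$ with $\int_Hb(\phi h)\,dh=1$ for all such $\phi$. With $\tilde\mu$ the lift of $\mu$ to $Y_K$, define
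$$c_\mu(f):=\int_{Y_K}f(\phi(\hat\R))\,b(\phi)\,d\tilde\mu(\phi).$$
By Fubini's theorem and the unimodularity of $H$, this does not depend on $b$. The formula shows that $c_\mu$ is $\Gamma$-invariant and continuous in $\mu$. For $\mu=\delta_\phi$, the lift is a multiple of the sum of the Haar measures on the orbits $\gamma\phi H$, $\gamma\in\Gamma/\rho(\Lambda)$. This gives the second claim.

Let $c\neq0$ be a current on $QC_K$. For each side of $\sigma\in QC_K$, the boundary values of the Riemann maps from the upper half-plane onto that side form one $H$-orbit in $Y_{K^2}$. Average the Haar measures of these two orbits and integrate against $c$. The result is invariant under $\Gamma$ and $H$, and is locally finite by properness. So it descends to a multiple of a laminar measure $\mu$, and $c$ is the same multiple of $c_\mu$.
\end{proof}

\section{Proof of Theorem \ref{dense.thm}: Part I}

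In this section we close up surfaces whose boundary curves are good. Let $P$ be a compact oriented hyperbolic surface with geodesic boundary. A {\em boundary frame} is a positive frame whose first vector is tangent to $\partial P$ and whose second vector points inward. We call $P$ an {\em $(R,\varepsilon)$-bordered surface in $X_K$} if it is equipped with an $\varepsilon$-pseudo-orbit $x:\Fr(P)\to X_K$, and each boundary component has length $\ell\in\{2R,4R\}$ and comes with a boundary frame $q$ and an $(\ell,\varepsilon)$-periodic frame $\xi$ such that
\begin{equation}\label{border}
d(x(qa_t),\xi a_t)\leq\varepsilon\quad\mbox{for }0\leq t\leq\ell.
\end{equation}

\begin{thm}\label{fill.thm}
Given $K$ and $\delta>0$, there are $\varepsilon>0$ and $R_0$ such that for each $R\geq R_0$ there is a constant $A$ with the following property. Every $(R,\varepsilon)$-bordered surface $P$ in $X_K$ with $n$ boundary components embeds isometrically, preserving orientation, in a closed oriented hyperbolic surface $S$ with
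$$\area(S\setminus P)\leq An,$$
and its pseudo-orbit extends to a $\delta$-pseudo-orbit $\Fr(S)\to X_K$.
\end{thm}

We begin with the pieces that will join the boundary curves.

\begin{lemm}\label{piece.lemm}
Let $\delta'>0$. If $\varepsilon$ is small and then $R$ is large, there is $A_0$ such that the following holds. For $\ell\in\{2R,4R\}$ and each $(\ell,\varepsilon)$-periodic frame $\xi$, there are a closed oriented hyperbolic surface $\Sigma$ of area at most $A_0$, a $\delta'$-pseudo-orbit $y:\Fr(\Sigma)\to F(M)$, and a positive frame $p$ such that
\begin{itemize}
\item $p$ is tangent to a simple closed geodesic of length $\ell$, which has an embedded collar of width $1$ on each side;
\item $d(y(pa_t),\xi a_t)\leq\delta'$ for $0\leq t\leq\ell$.
\end{itemize}
\end{lemm}

\begin{proof}
The geodesic of $\xi$ is $(\ell/2,\varepsilon)$-good. By Theorem \ref{km.thm} (a), it is a cuff of a good assembly with a foot frame $e(p)=\xi a_z$, where $z=O(\varepsilon)$. Then \eqref{affine} gives $d(e(pa_t),\xi a_t)=O(\varepsilon)$ for $0\leq t\leq\ell$.

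Every frame of the model can be written as $qk$, where $q$ is a cuff frame and $|k|$ is bounded by a universal constant $D_0$. Choose one such expression, with $k=1$ for cuff frames, and set $y(qk):=e(q)k$. By Theorem \ref{km.thm} (b) with $D=2D_0+1$, this is a $\delta'$-pseudo-orbit when $\varepsilon$ is small.

By Scott's theorem \cite{scott}, the $1$-neighborhood of the core geodesic in the annular cover associated with the cuff embeds in a finite cover $\Sigma$ of the model. Lift $p$ to this geodesic, pull back $y$, and orient $\Sigma$ so that $p$ is positive. There are finitely many good pants, and one $\Sigma$ can be fixed for each of their feet. This gives $A_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill.thm}]
Take $\delta'$ small, and take $\varepsilon\leq\delta'$ and $R$ as in Lemma \ref{piece.lemm}. We write $o(1)$ for quantities that tend to zero with $\delta'$, at a rate depending only on $K$ and $M$. By periodicity, \eqref{border} holds with $o(1)$ in place of $\varepsilon$ for all $|t|\leq3\ell$.

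\smallskip
\noindent{\em Balancing the boundary.} Consider the finitely many oriented closed geodesics whose complex length is within $\varepsilon$ of $2R$ or $4R$. Let $\mathcal Z$ be the abelian group they generate, with relations $\bar\gamma=-\gamma$, where $\bar\gamma$ is the reverse of $\gamma$. We have $\bar\gamma\neq\gamma$ because $\Gamma$ is torsion-free, so $\mathcal Z$ is free of finite rank. A bordered surface $P$ defines $[\partial P]\in\mathcal Z$, the sum of the geodesics of its frames $\xi$.

Let $\bar P$ be $P$ with the opposite orientation and the same pseudo-orbit. Replacing $q$ and $\xi$ by $q\omega a_{i\pi}$ and $\xi\omega a_{i\pi}$, we see that $\bar P$ satisfies \eqref{border} with error $o(1)$, and that $[\partial\bar P]=-[\partial P]$.

The classes of {\em all} $(R,\varepsilon)$-bordered surfaces in $X_K$ generate a subgroup of $\mathcal Z$. It is therefore generated by the classes of finitely many of them, $P_1,\ldots,P_k$, which we fix. Coordinates in a basis of this subgroup are linear functions. So there is a constant $C$ such that, for every bordered surface $P$ with $n$ boundary components,
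$$[\partial P]+\sum_jn_j[\partial P_j]=0\quad\mbox{with }n_j\in\Z\mbox{ and }\sum_j|n_j|\leq Cn.$$
Let $P'$ be the disjoint union of $P$ with $|n_j|$ copies of $P_j$ or $\bar P_j$, according to the sign of $n_j$. The area of $P'\setminus P$ and the number of components of $\partial P'$ are at most $C'n$, with $C'$ independent of $P$. These components can be grouped in pairs that follow mutually reverse geodesics.

\smallskip
\noindent{\em Joining a pair.} Let $\beta,\beta'$ be such a pair, with frames $q,\xi$ and $q',\xi'$. Both curves have the same length $\ell$. The frames $\xi$ and $\xi'\omega$ are tangent to the same oriented geodesic, so $\xi'\omega a_s=\xi a_{i\theta}$ for some $s\in[0,2\ell]$ and $\theta\in[0,2\pi]$. The frame $q'':=q'\omega a_s$ is positive, is tangent to $\beta'$, has its second vector pointing outward, and satisfies
$$d(x(q''a_t),\xi a_{i\theta}a_t)=o(1)\quad\mbox{for }0\leq t\leq\ell.$$

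Let $m=\lceil2\pi/\delta'\rceil$. For $j=0,\ldots,m$, apply Lemma \ref{piece.lemm} to $\xi a_{ij\theta/m}$ to obtain $(\Sigma_j,y_j,p_j)$. Cut $\Sigma_j$ along the geodesic of $p_j$. Call the two new boundary curves $\beta_j^+$ and $\beta_j^-$, where the second vector of $p_j$ points inward along $\beta^+_j$. Glue
$$\beta\mbox{ to }\beta_0^-,\qquad\beta_j^+\mbox{ to }\beta_{j+1}^-\quad(0\leq j<m),\qquad\beta_m^+\mbox{ to }\beta',$$
by matching $qa_t$ with $p_0a_t$, $p_ja_t$ with $p_{j+1}a_t$, and $p_ma_t$ with $q''a_t$. These identifications respect the hyperbolic structures and the orientations. Since $a_{i\theta/m}$ commutes with $a_t$, the two pseudo-orbits differ by $o(1)$ at the matched frames, and hence at all frames over each gluing curve.

\smallskip
Doing this for all pairs gives a closed oriented surface $S$ with $\area(S\setminus P)\leq C'(1+(m+1)A_0)n$. On the gluing curves we use either of the two values, keeping those of $P$ on $\partial P$. Because of the collars, a geodesic segment of length at most $1$ that enters one of the pieces $\Sigma_j$ ends there. So it crosses at most two gluing curves. Splitting it at the crossings and using equicontinuity, we see that the resulting map $\Fr(S)\to X_K$ is an $o(1)$-pseudo-orbit. It is a $\delta$-pseudo-orbit if $\delta'$ is small.
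\end{proof}

\section{Proof of Theorem \ref{dense.thm}: Part II}

Fix $K>1$. Lemma \ref{extension.lemm} extends each $\phi\in Y_K$ equivariantly to a $K_1$-quasiconformal map $\hat\phi$ that is smooth off $\hat\R$. Set
$$K_2:=KK_1\quad\mbox{and}\quad K':=K^*(K_2).$$
Then $K'$ depends only on $K$ and tends to $1$ as $K\to1$.

\subsection{Smoothing the funnels}
Fix a diffeomorphism $\chi$ of $[-\pi/2,\pi/2]$ that is the identity near the endpoints and has $K^{-1}\leq\chi'\leq K$ and $\theta_0:=\chi(0)>0$. The map $j_0(re^{i\theta}):=re^{i\chi(\theta)}$ is a $K$-quasiconformal homeomorphism of $\{{\rm Re}\,\zeta>0\}$ that commutes with $a_t$.

Let $S_0$ be a compact connected oriented hyperbolic surface with nonempty geodesic boundary. Let $F<H$ be its fundamental group and $\tilde S_0\subset\H^2$ its universal cover. Each component $I$ of the complement in $\hat\R$ of the limit set of $F$ has the form $h_I((0,\infty))$, where $h_I\in H$ is unique up to right multiplication by $a_t$. The discs $h_I(\{{\rm Re}\,\zeta>0\})$ are pairwise disjoint. Define $j$ to be $h_Ij_0h_I^{-1}$ on each of them, and the identity elsewhere. Then $j$ commutes with $F$. It is $K$-quasiconformal, since it is the uniform limit of the maps obtained by using finitely many of the discs. Therefore
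$$J:X_K\to X_{K_2},\qquad J(\Gamma\phi):=\Gamma\,(\hat\phi\circ j)|_{\hat\R},$$
is continuous and $F$-equivariant.

\begin{lemm}\label{smooth.lemm}
For every $\varepsilon>0$ there is $r_0$, independent of $S_0$, such that the following hold for all $x\in X_K$.
\begin{itemize}
\item[(i)] If $h\in H$ and $ho\in\tilde S_0$ is at distance at least $r_0$ from $\partial\tilde S_0$, then $d(J(x)h,xh)\leq\varepsilon$.
\item[(ii)] If $h\in\hat H$ and $ho$ is at distance at least $r_0$ from $\tilde S_0$, then $J(x)h$ is within $\varepsilon$ of $F(M)$.
\end{itemize}
\end{lemm}

\begin{proof}
For $h\in H$ we have $\hat\phi jh=\widehat{\phi h}\circ h^{-1}jh$. In case (i), $h^{-1}jh$ is supported on disjoint discs that it preserves, and their spherical diameters tend to zero as $r_0\to\infty$. Thus it is uniformly close to the identity. The claim follows from the equicontinuity of normalized $K_1$-quasiconformal maps.

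For (ii), consider any sequence of surfaces $S_0$, with associated maps $j_n$, together with $\phi_n\in Y_K$ and frames $h_n$ whose distance from $\tilde S_0$ tends to infinity. It suffices to show that a subsequence of the normalized maps $(\hat\phi_nj_nh_n)^0$ converges on $\hat\R$ to the inclusion. The stabilizer of $o$ in $\hat H$ is compact and preserves $F(M)$, so we may replace $h_n$ by any frame at the same point.

That point lies in the half-plane over some interval $I_n$. Using the freedom in $h_{I_n}$, we may assume that
$$h_n(t)=h_{I_n}(c_n+y_nt),\quad\mbox{with }c_n\to1\mbox{ and }y_n\to0^+.$$
After composing with elements of $G$ and passing to a subsequence, the maps $\psi_n:=\phi_nh_{I_n}$ are normalized and converge. For $t>0$ we have
$$\hat\phi_nj_nh_{I_n}(t)=\hat\psi_n(e^{i\theta_0}t)=:\alpha_n(t).$$
By Lemma \ref{extension.lemm}, $\alpha_n$ converges in $C^1_{\rm loc}$ to an immersion $\alpha:(0,\infty)\to\C$. Hence
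$$\frac{\hat\phi_nj_nh_n(t)-\alpha_n(c_n)}{y_n\alpha'(1)}\to t\quad\mbox{for every }t\in\R.$$
These maps belong to $Y_{K_2}$, so the convergence is uniform on $\hat\R$.
\end{proof}

\subsection{Choice of constants}
Let $\mu$ be a laminar measure on $X_K$. Fix $0<\eta<1$ and a finite set $\mathcal F$ of continuous functions $X_{K'}\to[-1,1]$. Since $X_{K'}$ is a compact metric space, it suffices to find a closed $\phi\in Y_{K'}$ such that
\begin{equation}\label{goal}
|\delta_\phi(f)-\mu(f)|\leq4\eta\quad\mbox{for all }f\in\mathcal F.
\end{equation}
We make the following choices, in this order.
\begin{enumerate}
\item Take $\varepsilon_0$ so that each $f\in\mathcal F$ varies by at most $\eta$ on sets of diameter at most $2\varepsilon_0$. Let $\delta$ be given by Lemma \ref{closing.lemm} for $K_2$ and $\varepsilon_0$.
\item Let $\varepsilon$ and $R_0$ be given by Theorem \ref{fill.thm} for $K_2$ and $\delta$.
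\item Take $\varepsilon_1$ small in terms of $\varepsilon$, $K_2$, and $M$, as required in Lemma \ref{bordered.lemm} below. Let $T$ be given by (F1) for $\varepsilon_1$.
\item Take $R\geq\max\{R_0,T+2\}$ with $\sinh(R/2)\geq4\cosh(T/2)$. Let $A$ be given by Theorem \ref{fill.thm}.
\item Take $\varepsilon_2\leq\varepsilon_0$ so that $d(x,x')\leq\varepsilon_2$ in $X_{K_2}$ implies $d(xk,x'k)\leq\varepsilon_1$ for all $|k|\leq R$. Let $r_0$ be given by Lemma \ref{smooth.lemm} for $\varepsilon_2$.
\item Take an integer $N\geq4$ with $\sinh(r_0+R)\sinh\frac1{2N}\leq1$.
\item Take $S_0$ with one boundary component, of length $1$, and with genus so large that
\begin{equation}\label{large}
\sinh r_0+\pi N+AN\leq\eta\area(S_0).
\end{equation}
\end{enumerate}

\subsection{A pseudo-orbit on a finite cover}
Consider the right-angled pentagon with consecutive sides $\frac1{2N},r,\frac R2,b,c$, where
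$$\sinh b\,\sinh\tfrac R2=\cosh\tfrac1{2N},\quad\sinh r\,\sinh\tfrac1{2N}=\cosh b,\quad\cosh c=\sinh r\,\sinh\tfrac R2.$$
Our choices give
\begin{equation}\label{pentagon}
2b\cosh(T/2)\leq1,\qquad r\geq r_0+R,\qquad c\geq R/2.
\end{equation}
Doubling the pentagon along the side $r$ gives a right-angled hexagon with a base of length $1/N$ and an opposite side of length $R$. Attach $N$ copies of the hexagon to $\partial S_0$ along their bases, and glue consecutive copies along the sides of length $c$.

The result is a hyperbolic surface $S_1$ of area $\area(S_0)+\pi N$. Its boundary is a convex right-angled polygon in which $N$ {\em long sides}, of length $R$, alternate with $N$ {\em short sides}, of length $2b$. Its universal cover $\tilde S_1$ is a convex $F$-invariant subset of $\H^2$, and the long sides are at distance $r$ from $\tilde S_0$.

Let $\mathcal D\subset\hat H$ be the set of frames over a bounded Borel fundamental domain for $F$ in $\tilde S_1$. The group $F$ is free and preserves $\mu$. So Lemma \ref{bowen.lemm} gives a finite right $F$-set $V$ and points $x_v\in X_K$, $v\in V$, that are as close as we wish to being equivariant and distributed like $\mu$. Let $S_V$ be the cover of $S_1$ of degree $|V|$ obtained from $V\times\tilde S_1$ by identifying $(v\lambda,z)$ with $(v,\lambda z)$ for $\lambda\in F$. Its frames are parametrized by $V\times\mathcal D$, and we define
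$$x^1:\Fr(S_V)\to X_{K_2},\qquad x^1(v,h):=J(x_v)h.$$
If the approximation in Lemma \ref{bowen.lemm} is fine enough, then
\begin{align}
d(x^1(pk),x^1(p)k)&\leq\varepsilon_1&&\mbox{whenever $|k|\leq R$ and $pk$ is defined,}\label{fine}\\
\Big|\frac1{|V|}\sum_{v\in V}f(x_vh)-\mu(f)\Big|&\leq\eta&&\mbox{for all }f\in\mathcal F\mbox{ and }h\in\mathcal D\cap H.\label{stat}
\end{align}
To see \eqref{fine}, let $p=(v,h)$ and write $hk=\lambda h'$ with $h'\in\mathcal D$. Here $\lambda$ belongs to a fixed finite subset of $F$. The two points being compared are $J(x_{v\lambda})h'$ and $J(x_v)\lambda h'=J(x_v\lambda)h'$, and $J$ is uniformly continuous. To see \eqref{stat}, note that the functions $x\mapsto f(xh)$ form an equicontinuous family. They all have integral $\mu(f)$, because $\mu$ is invariant under the whole of $H$.

Suppose that $p$ is a frame within distance $R$ of a long side. By \eqref{pentagon} and Lemma \ref{smooth.lemm} (ii), there is $\xi_p\in F(M)$ within $\varepsilon_2$ of $x^1(p)$. Thus
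\begin{equation}\label{flat}
d(x^1(pk),\xi_pk)\leq2\varepsilon_1\quad\mbox{whenever $|k|\leq R$ and $pk$ is defined.}
\end{equation}

\subsection{Bridges}
Let $\nu$ be the permutation that sends each short side of $S_V$ to the next one along the oriented boundary. Let $\iota$ be a permutation of the short sides that preserves each boundary polygon and reverses its cyclic order, so that $\nu\iota=\iota\nu^{-1}$. Number the components of $S_V$, and choose two non-consecutive short sides $s_i,s_i'$ on one polygon of the $i$-th component. Let $\sigma$ be the product of the transpositions $(s_i'\ s_{i+1})$.

Take two copies of $S_V$, both with their given orientation. Glue each short side $s$ of the first copy to the side $\iota\sigma(s)$ of the second, reversing the boundary direction. We obtain an oriented hyperbolic surface $P$ with geodesic boundary. It is connected: the sides fixed by $\sigma$ join the two copies of each component, and the other sides join consecutive components.

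Following $\partial P$ along two long sides induces the permutation
$$(\iota\sigma)^{-1}\nu(\iota\sigma)\nu=\sigma\circ(\nu^{-1}\sigma\nu)$$
of the short sides of the first copy. This is a product of two involutions with disjoint supports. Hence each component of $\partial P$ consists of two or four long sides, and there are at most $N|V|$ components.

A {\em bridge} is the $T/2$-neighborhood in $P$ of a glued short side. By \eqref{pentagon} and $R\geq T+2$, the bridges are disjoint embedded strips. Each is bounded by two arcs of $\partial P$ of length $T$ and by two {\em ends} of length at most $1$. Its {\em core} is the geodesic segment of length $T$ that bisects the short side orthogonally.

Let $p$ and $p'=pa_T$ be frames tangent to the core at its two endpoints. By (F1) there is $\zeta\in F(M)$ with
$$d(\zeta,\xi_p)\leq\varepsilon_1\quad\mbox{and}\quad d(\zeta a_T,\xi_{p'})\leq\varepsilon_1.$$
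Developing the bridge into $\H^2$, we write its frames uniquely as $pk$ and set $x(pk):=\zeta k$. Outside the bridges we set $x:=x^1$.

\begin{lemm}\label{bordered.lemm}
If $\varepsilon_1$ is small in terms of $\varepsilon$, $K_2$, and $M$, then $(P,x)$ is an $(R,\varepsilon)$-bordered surface in $X_{K_2}$.
\end{lemm}

\begin{proof}
A frame within distance $1$ of an end of a bridge has the form $pk$ or $p'k$ with $|k|\leq2$. By \eqref{flat}, the value of $x^1$ there is within $C\varepsilon_1$ of $\zeta k$ or of $\zeta a_Tk$, respectively. The constant $C$ does not depend on $T$ or $R$. On a bridge $x$ is exactly equivariant, and outside the bridges it satisfies \eqref{fine}. By equicontinuity of the action of $\{|k|\leq1\}$, the map $x$ is an $\varepsilon$-pseudo-orbit when $\varepsilon_1$ is small.

Let $q$ be a boundary frame. Its boundary component has length $2R$ or $4R$, and splits into at most eight arcs, of lengths $T$ and $R-T$ alternately. On an arc in a bridge, $x(qa_t)$ is an orbit of the frame flow. On each other arc it is within $2\varepsilon_1$ of such an orbit, by \eqref{flat}. The jumps between consecutive orbits are at most $(C+2)\varepsilon_1$. So (F2), applied with $\varepsilon/2$, gives \eqref{border} when $\varepsilon_1$ is small.
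\end{proof}

\subsection{End of the proof}
Apply Theorem \ref{fill.thm} to $P$, and let $S=\Lambda\backslash\H^2$ be the component of the closed surface that contains $P$. Lemma \ref{closing.lemm} gives a closed $\phi\in Y_{K'}$ such that $\Gam\phi h$ is within $\varepsilon_0$ of $x(\Lambda h)$ for all $h\in H$.

Let $S_0'\subset S_0$ be the set of points at distance at least $r_0$ from the boundary. Its complement has area at most $\sinh r_0$. Let $S'\subset S$ be the preimage of $S_0'$ in the two copies of $S_V$. By \eqref{large},
$$\area(S\setminus S')\leq2|V|(\sinh r_0+\pi N)+AN|V|\leq\eta\area(S).$$
At a positive frame $(v,h)$ over $S'$, Lemma \ref{smooth.lemm} (i) shows that the orbit of $\phi$ is within $2\varepsilon_0$ of $x_vh$. By \eqref{stat}, the mean of $f\in\mathcal F$ over this part of the orbit is within $2\eta$ of $\mu(f)$. The rest of the orbit has measure at most $\eta$, and $|f|\leq1$. This proves \eqref{goal} and Theorem \ref{dense.thm}. \qed

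\section{Proof of Theorem \ref{entropy.thm}}

Denote the genus of $\Pi$ by $l(\Pi)$, and set
$$\alpha(g):=\inf\Big\{\frac{\area_g(\Pi)}{4\pi(l(\Pi)-1)}:\Pi\mbox{ quasi-Fuchsian}\Big\}>0.$$
Least area maps in these classes exist and are immersions \cite{schoen-yau}, so we may use arbitrary smooth maps as competitors. The counting argument below is the one of \cite{cmn,lowe-neves}.

\begin{lemm}\label{count.lemm}
$E_{\rm all}(g)\geq2/\alpha(g)$ and $E_{\rm all}(g_0)\leq2/a_*$.
\end{lemm}

\begin{proof}
Let $\Pi$ be quasi-Fuchsian of genus $l$, with $\area_g(\Pi)=4\pi(l-1)\beta$. By \cite{muller-puchta}, the logarithm of the number of its subgroups of index $k$ is asymptotic to $(2l-2)k\ln k$. An element of $\Gamma$ that conjugates two of them preserves the limit set, and $\Pi$ has finite index in the stabilizer of that set. So each conjugacy class contains $O(k)$ of these subgroups. Each has area at most $k\area_g(\Pi)$. Taking $k=\lfloor(L-1)/(\beta(l-1))\rfloor$ gives $E_{\rm all}(g)\geq2/\beta$, and the first inequality follows.

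Every surface subgroup $\Pi<\Gamma$ is an algebraic limit of quasi-Fuchsian groups \cite{brock-bromberg}. A smooth equivariant map for $\Pi$ can be perturbed to smooth equivariant maps for the nearby representations, with areas that converge. Hence $\area_{g_0}(\Pi)\geq4\pi(l(\Pi)-1)a_*$. By \cite{km-count} there are at most $(Cl)^{2l}$ classes of genus at most $l$. This gives the second inequality.
\end{proof}

We next express area as a continuous function on $X_K$. By Benoist--Hulin \cite{bh1,bh2}, for each $\phi\in Y_K$ there is a unique harmonic map $w_\phi:\H^2\to\H^3$ at bounded distance from $u_\phi$, and the distance is bounded in terms of $K$. Uniqueness makes $\phi\mapsto w_\phi$ equivariant under $G$ and $H$. Together with the interior estimates for harmonic maps, it also makes this assignment continuous into $C^\infty_{\rm loc}$.

Let $\mathcal A(\phi)$ be the Jacobian at $o$ of $w_\phi:\H^2\to(\H^3,g)$. It is a continuous function on $X_K$. If $\phi$ is closed, with surface group $\Pi$, then $w_\phi$ descends to a map in the class $\Pi$, and so
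\begin{equation}\label{area.bound}
\area_g(\Pi)\leq4\pi(l(\Pi)-1)\,\delta_\phi(\mathcal A).
\end{equation}

\subsection{Proof of inequality}
Let $Q$ be a quasi-Fuchsian manifold. Parametrize a least area surface of $Q$ conformally by $\Lambda\backslash\H^2$. It lifts to a harmonic immersion $w:\H^2\to\H^3$ that is equivariant under a representation $\rho:\Lambda\to G$. Since $w$ is a quasi-isometric embedding, we have $w=w_\psi$ for some $K>1$ and $\psi\in Y_K$.

Let $\Lambda$ act on $F(M)\times H$ by $\lambda(\xi,h)=(\xi\rho(\lambda)^{-1},\lambda h)$. The quotient is compact, and the Haar measures induce on it a probability measure that is invariant under the right action of $H$. Its image under $(\xi,h)\mapsto\xi\psi h$ is a laminar measure $\mu_Q$ on $X_K$.

\begin{prop}\label{average.prop}
$\mu_Q(\mathcal A)=a(Q)\Area(g/g_0)$.
\end{prop}

\begin{proof}
Fix $h$. The number $\mathcal A(\xi\psi h)$ is the $g_0$-Jacobian of $w$ at $ho$, multiplied by the ratio of the area elements of $g$ and $g_0$ on the tangent plane of $\xi\circ w$ at $ho$. As $\xi$ ranges over $F(M)$, that plane is uniformly distributed in $Gr_2(M)$. Integrate first in $\xi$, and then in $h$ over a fundamental domain of $\Lambda$.
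\end{proof}

Apply Theorem \ref{dense.thm} to $\mu_Q$. From \eqref{area.bound} we get $\alpha(g)\leq a(Q)\Area(g/g_0)$ for every $Q$. Lemma \ref{count.lemm} then gives
$$\Area(g/g_0)E_{\rm all}(g)\geq2/a_*.$$
The same lemma gives equality for $g_0$, and hence for its constant multiples.

\subsection{Proof of rigidity}
Suppose that $g$ is not a constant multiple of $g_0$. We use the following theorem of Lowe and Neves \cite[Section 6.2]{lowe-neves}: if all the totally geodesic planes of $\H^3$ are minimal for the lift of a metric on $M$, then that metric is a constant multiple of $g_0$.

Consider a surface with tangent plane $\tau$ and vector-valued second fundamental form $B$ with respect to $g_0$. Its mean curvature vector $\vec H_g(\tau,B)$ with respect to $g$ is an affine function of $B$. Let $\kappa$ be the mean over $Gr_2(M)$ of $|\vec H_g(\tau,0)|_g^2$ times the ratio of the area elements. By the theorem just quoted, $\kappa>0$.

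For $Q$ and $w$ as above, choose a smooth function $\beta$ that vanishes near $0$ and equals $1$ on the range of the $g_0$-Jacobian of $w$. For $\phi\in Y_{K'}$ and $0\leq t\leq1$ set
$$w_\phi^t:=\exp^g_{w_\phi}\big(t\,\beta({\rm Jac}_{g_0}w_\phi)\,\vec H_g\big),$$
where $\vec H_g$ is the mean curvature vector of $w_\phi$ at the points where it is an immersion. The $g$-Jacobian $\mathcal A_t(\phi)$ of $w^t_\phi$ at $o$ is continuous on $X_{K'}$, and \eqref{area.bound} holds with $\mathcal A_t$ in place of $\mathcal A$. So Theorem \ref{dense.thm} gives $\alpha(g)\leq\mu_Q(\mathcal A_t)$.

The immersion $w$ is stable, so $B$ and its derivative are bounded by universal constants \cite{schoen}. By the first variation formula, on the support of $\mu_Q$ we have
$$\mathcal A_t\leq\big(1-t|\vec H_g|_g^2+Ct^2\big)\mathcal A,$$
where $C$ depends only on $g$. Since $B$ is trace-free, the rotation by $\pi/2$ about the normal line fixes $\tau$ and changes $B$ into $-B$. Moreover
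$$|\vec H_g(\tau,B)|_g^2+|\vec H_g(\tau,-B)|_g^2\geq2|\vec H_g(\tau,0)|_g^2.$$
Integrating as in Proposition \ref{average.prop}, we obtain
$$\alpha(g)\leq a(Q)\big((1+Ct^2)\Area(g/g_0)-\kappa t\big).$$
Fix a small $t>0$, independent of $Q$, and take the infimum over $Q$. This gives $\alpha(g)<a_*\Area(g/g_0)$. By Lemma \ref{count.lemm}, the inequality in Theorem \ref{entropy.thm} is strict. \qed

\appendix

\section{Auxiliary Results}

\subsection{A natural extension}

\begin{lemm}\label{extension.lemm}
For each $K$ there is $K_1\geq K$, with $K_1\to1$ as $K\to1$, and a $K_1$-quasiconformal extension $\hat\phi$ of each $\phi\in Y_K$, such that
\begin{itemize}
\item $\widehat{\gamma\phi h}=\gamma\hat\phi h$ for all $\gamma\in G$ and $h\in H$;
\item $\hat\phi$ is a diffeomorphism on $\hat\C\setminus\hat\R$;
\item $\hat\phi$ depends continuously on $\phi$, uniformly on $\hat\C$ and in $C^1_{\rm loc}(\hat\C\setminus\hat\R)$.
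\end{itemize}
\end{lemm}

\begin{proof}
Let $U$ be the upper or lower half-plane, and let $f$ be a $K$-quasiconformal extension of $\phi$. The domain $f(U)$ depends only on $\phi$, because $f$ preserves orientation. Let $\psi:U\to f(U)$ be a Riemann map. Then $\psi^{-1}\phi$ is the boundary value of a $K$-quasiconformal self-map of $U$. On $U$ we set
$$\hat\phi:=\psi\circ{\rm DE}(\psi^{-1}\phi),$$
where DE is the Douady--Earle extension \cite{douady-earle}. This extension is conformally natural, is a diffeomorphism of $U$, and depends continuously in $C^\infty_{\rm loc}$ on the boundary map. It is $K_1$-quasiconformal, with $K_1\to1$ as $K\to1$. Naturality shows that $\hat\phi$ does not depend on $\psi$ and is equivariant. Since $\hat\R$ is removable, $\hat\phi$ is $K_1$-quasiconformal on $\hat\C$.

Suppose that $\phi_n\to\phi$. Choose extensions $f_n$, and Riemann maps $\psi_n$ such that $\psi_n^{-1}f_n$ fixes $0,1,\infty$. Along a subsequence, $f_n$ and $\psi_n^{-1}f_n$ converge uniformly to homeomorphisms. So $\psi_n$ converges to a Riemann map for $\phi$. The continuity of DE and the compactness of normalized quasiconformal maps give the last claim.
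\end{proof}

\subsection{A lemma of Bowen}
The following is essentially due to Bowen \cite{bowen}. We include the short proof.

\begin{lemm}\label{bowen.lemm}
Let a finitely generated free group $F$ act on the right on a compact metric space $X$ by homeomorphisms that preserve a probability measure $\mu$. Given $\delta>0$ and a finite set $E\subset F$, there are a finite right $F$-set $V$ and points $x_v\in X$, $v\in V$, such that
\begin{itemize}
\item $d(x_{v\lambda},x_v\lambda)\leq\delta$ for all $v\in V$ and $\lambda\in E$;
\item $|V|^{-1}\sum_v\delta_{x_v}$ is within $\delta$ of $\mu$ in the Prokhorov metric.
\end{itemize}
\end{lemm}

\begin{proof}
By uniform continuity we may assume that $E$ is a free basis. Partition $X$ into nonempty Borel sets $B_1,\ldots,B_m$ of small diameter, and choose $b_i\in B_i$. The numbers $n_i=\mu(B_i)$ and $n^s_{ij}=\mu(B_is\cap B_j)$, $s\in E$, are a nonnegative solution of
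$$\sum_jn^s_{ij}=n_i,\qquad\sum_in^s_{ij}=n_j.$$
This system has integer coefficients. So it has nonnegative rational solutions that are arbitrarily close to the given one and have the same vanishing entries. Take one and clear denominators.

Let $V$ be the disjoint union of sets $V_i$ with $n_i$ elements, and put $x_v:=b_i$ for $v\in V_i$. For each $s\in E$, the equations allow us to choose a permutation of $V$ that sends exactly $n^s_{ij}$ elements of $V_i$ into $V_j$. Since $F$ is free, these permutations define an action. If $v\in V_i$ and $vs\in V_j$, then $B_is\cap B_j\neq\emptyset$, so $x_{vs}$ is close to $x_vs$. The second property holds because $|V_i|/|V|$ is close to $\mu(B_i)$.
\end{proof}

\end{document}
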